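# Eventual categoricity for abstract elementary classes with amalgamation, in ZFC

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Shelah's eventual categoricity conjecture for abstract elementary classes (AECs) with amalgamation, assuming no cardinal arithmetic and no large cardinals. The main step removes the successor hypothesis from Shelah's downward categoricity transfer. For tame classes with amalgamation we obtain the conjecture with its conjectured threshold $\beth_{(2^{\mathrm{LS}})^+}$.

## 1. Introduction

Put $h(\kappa)=\beth_{(2^\kappa)^+}$. For an AEC $K$, let $H_1=h(\mathrm{LS}(K))$ and $H_{k+1}=h(H_k)$. Shelah's *categoricity conjecture* says that categoricity in one cardinal $\ge H_1$ implies categoricity in all cardinals $\ge H_1$. The *eventual* conjecture asks only for some threshold depending on $\mathrm{LS}(K)$. These are the test problems behind the superstability theory of AECs, including Boney and Vasey's theorem on chains of saturated models [BV17].

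The main known results are the following.

- Shelah [Sh99]: with amalgamation, categoricity in a **successor** $\lambda\ge H_2$ implies categoricity throughout $[H_2,\lambda]$.
- Grossberg and VanDieren [GV06] and Vasey [Va17a]: the conjecture holds for tame classes with amalgamation if the starting cardinal is a **successor**, or if the class **has primes**.
- Shelah and Vasey [SV24] and Vasey [Va19]: the conjecture holds for classes with amalgamation under **weak GCH** ($2^\mu<2^{\mu^+}$ for all $\mu$).
- Shelah and Vasey [SV24]: the eventual conjecture holds for all AECs given a proper class of **strongly compact** cardinals, or a proper class of measurables together with weak GCH.

Espíndola has announced topos-theoretic proofs of the eventual conjecture in preprints, beginning with [Es19]. I know of no published version and do not use them.

All of the following are theorems of ZFC.

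**Theorem A.** *If an AEC with amalgamation is categorical in some $\lambda\ge H_3$, then it is categorical in every cardinal in $[H_2,\lambda]$.*

**Theorem B.** *For every cardinal $\kappa$ there is a cardinal $\mu$ with this property: if $K$ has amalgamation, $\mathrm{LS}(K)\le\kappa$, and $K$ is categorical in one cardinal $\ge\mu$, then $K$ is categorical in every cardinal $\ge H_2$.*

**Theorem C.** *Let $K$ be an $\mathrm{LS}(K)$-tame AEC with amalgamation and arbitrarily large models. If $K$ is categorical in some $\lambda>\mathrm{LS}(K)$, then it is categorical in every cardinal $\ge\min(\lambda,H_1)$.*

**Theorem D.** *If there is a proper class of measurable cardinals, then the eventual categoricity conjecture holds for all AECs.*

The threshold $\mu$ in Theorem B is not explicit, and we do not remove amalgamation in ZFC.

*Proof of B, C and D from A.* Up to renaming symbols, there is only a set of AECs with $\mathrm{LS}(K)\le\kappa$. Choose $\mu$ above every bounded categoricity spectrum of such a class. A class categorical in some cardinal $\ge\mu$ is then categorical in a proper class of cardinals, and Theorem A gives B.

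If $K$ is categorical in a proper class of cardinals and $\kappa>\mathrm{LS}(K)$ is measurable, then $K_{\ge\kappa}$ has amalgamation [KS96, Bo14]. So the same argument gives D.

Under the hypotheses of C, Vasey [Va17a] proved the following three statements.

1. $K$ is categorical in a proper class of cardinals.
2. Categoricity in a successor $\lambda_1>\mathrm{LS}(K)^+$ implies categoricity in all cardinals $\ge\min(\lambda_1,H_1)$.
3. Categoricity in a successor $\lambda_1>\lambda$ implies categoricity throughout $[\lambda,\lambda_1]$.

By (1) and Theorem A, such a successor exists. ∎

**Method.** Theorem A reduces to showing that there are no Vaughtian pairs of saturated models. From a Vaughtian pair we build an Ehrenfeucht–Mostowski (EM) functor whose models realize a certain type only boundedly often.

The functor is built one dimension at a time, as in Shelah's theory of excellence [Sh83, SV24]. This requires uniqueness of higher-dimensional amalgams, which is where weak GCH was used before. We prove uniqueness in the class of EM functors into $K$, rather than in $K$. In that class a failure of uniqueness can be copied to larger cardinals by enlarging the index orders, and a counting argument then refutes it (Theorem 6.1). Enlarging index orders plays the role that ultralimits play in [KS96].

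We use the basic theory of AECs, Galois types and EM models as in [Ba09]. In particular, saturation is the same as model-homogeneity.

## 2. Reduction to Vaughtian pairs

Fix $K$ with amalgamation, categorical in $\lambda\ge H_3$. Amalgamation partitions $K$ into AECs with joint embedding. Any part with a model of size $\ge H_1$ has one of size $\lambda$, so there is only one such part. We may therefore assume that $K$ has a monster model $\mathfrak C$. We also add a sort for $k$-tuples for each $k<\omega$, so that facts about types of elements apply to finite tuples.

A type $p$ over $N$ *does not $\chi$-split over* $N_0$ if $f(p{\restriction}N_1)=p{\restriction}N_2$ whenever $N_0\le N_1,N_2\le N$ have size $\chi$ and $f:N_1\cong N_2$ fixes $N_0$.

**Fact 2.1** (see [Va17b], especially Corollary 5.7, which builds on [Sh99, ShVi99, VD16]).

1. Every model of size $\ge\lambda$ is $\lambda$-saturated.
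2. Let $\mathrm{LS}(K)\le\chi<\lambda$. Then $K$ is stable in $\chi$, so every type over a model of size $\ge\chi$ does not $\chi$-split over some submodel of size $\chi$. Moreover, let $(N_i)_{i\le\delta}$ be a continuous chain in $K_\chi$, with $\delta$ a limit and each $N_{i+1}$ universal over $N_i$. Then every type over $N_\delta$ does not $\chi$-split over some $N_i$ with $i<\delta$.
3. Let $\mathrm{LS}(K)<\chi<\lambda$. Unions of chains of $\chi$-saturated models are $\chi$-saturated. Every subset of size $\chi$ of a $\chi$-saturated model lies in a saturated submodel of size $\chi$.
4. (Weak tameness.) There is $\theta_0\in[\mathrm{LS}(K),H_1)$ such that types over saturated models of size $<\lambda$ are determined by their restrictions to submodels of size $\le\theta_0$.

Put $\theta=\theta_0^+$. Most of the paper is devoted to the following theorem.

**Theorem 2.2.** *Let $M_0<M_1$ be distinct saturated models of size $\chi\in[H_1,\lambda)$. Let $p$ be a type over a submodel of $M_0$ of size $\theta$, with more than $\theta$ realizations in $\mathfrak C$. Then $p$ is realized in $M_1\setminus M_0$.*

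*Proof of Theorem A from Theorem 2.2.* This follows [Sh99, GV06].

There are a saturated $N_*$ of size $\theta$ and a nonalgebraic type $p$ over $N_*$ with at most one nonalgebraic extension to each saturated model of size $\theta$. Otherwise the usual binary tree of types, with Fact 2.1(3) at limit levels, contradicts stability in $\theta$. By weak tameness, $p$ has at most one nonalgebraic extension to each saturated model of size $<\lambda$.

The type $p$ has more than $\theta$ realizations. Indeed, $p$ does not $\theta_0$-split over some $N'$ of size $\theta_0$. If $N\ge N_*$ is saturated of size $\theta$, an isomorphism $N_*\to N$ over $N'$ carries $p$ to a nonalgebraic type over $N$. That type extends $p$, by nonsplitting and weak tameness.

Let $H_2\le|M|\le\lambda$. It suffices to show that $M$ is saturated. By Morley's omitting types theorem and Fact 2.1(1), $M$ is $H_1^+$-saturated, and we may assume $N_*\le M$.

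Suppose $M$ is not saturated, and let $\chi<|M|$ be least such that $M$ is not $\chi^+$-saturated. Then $M$ omits a type $r$ over some saturated $M_0$ of size $\chi$ with $N_*\le M_0\le M$. By Theorem 2.2 and Fact 2.1(3), $p$ has more than $\chi$ realizations in $M$.

Build continuous chains $M_\alpha\le M$ and $N_\alpha$ ($\alpha<\chi^+$) of saturated models of size $\chi$, with increasing embeddings $f_\alpha:M_\alpha\to N_\alpha$. Start with $f_0=\mathrm{id}$ and with $N_0$ realizing $r$. At a successor step, bookkeeping supplies a realization $c\in N_\alpha$ of $p$. If $c\notin f_\alpha(M_\alpha)$, choose a realization $c'\in M\setminus M_\alpha$. By uniqueness of nonalgebraic extensions we can arrange $f_{\alpha+1}(c')=c$.

For some $\alpha$, all realizations of $p$ in $N_\alpha$ lie in $f_\alpha(M_\alpha)$. Theorem 2.2 gives $N_\alpha=f_\alpha(M_\alpha)$. So $M$ realizes $r$, a contradiction. ∎

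**From now on, $M_0,M_1,p$ are a counterexample to Theorem 2.2.** Let $P$ be the set of realizations of $p$. We will construct a model of size $\lambda$ with at most $\theta$ elements in $P$. This contradicts Fact 2.1(1).

## 3. Morley tuples

Choose $a_*\in M_1\setminus M_0$. Choose $N_0\le M_0$ of size $\theta$, containing the domain of $p$, over which $\mathrm{tp}(a_*/M_0)$ does not $\theta$-split. Name the elements of $N_0$ by constants. Thus $\mathrm{LS}(K)=\theta$, every model contains $N_0$, and $P$ is invariant under automorphisms.

For a set $E$ of size $\le\theta$, define $q|E=f^{-1}(\mathrm{tp}(a_*/f(E)))$, where $f$ is any automorphism with $f(E)\subseteq M_0$. By nonsplitting and the saturation of $M_0$, this does not depend on $f$.

A tuple $\bar a$ is *Morley over* a set $E$ if each $a_i$ realizes $q|(E_0\cup\{a_j:j<i\})$ for every $E_0\subseteq E$ of size $\le\theta$. Its entries are distinct and lie outside $E$. Morley tuples of a given finite length have a unique type over each such $E_0$.

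Fix an EM functor $F$ from linear orders to $K$, with $|F(I)|=|I|+\theta$. Fix a $\theta^+$-saturated dense linear order $I_0$ without endpoints, of size $2^\theta$.

**Lemma 3.1.**

1. *There is $a\in F(I_0+\omega)$ whose image in $F(I_0+J+\omega)$ is Morley over $F(I_0+J)$, for every linear order $J$.*
2. *A permutation of a finite Morley tuple is Morley.*
3. *A finite tuple that is Morley over each member of a chain of $\theta^+$-saturated models is Morley over their union.*
4. *If a finite tuple is Morley over $E$ and $c\in P$, then it is Morley over $E\cup\{c\}$.*

*Proof.* (1) The model $F(I_0)$ embeds in $M_0$, so some element is Morley over it. Such an element exists in the saturated model $F(I_0+\lambda)$, hence, having finite support, in $F(I_0+\omega)$. Any suborder of $I_0+J$ of size $\theta$ embeds in $I_0$ by a map fixing its intersection with $I_0$. Now use the invariance of $q$.

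(2) It suffices to treat a pair over a set $E$ of size $\le\theta$. By (1) and Fact 2.1(1), there are Morley sequences of every length $<\lambda$. If a Morley pair and its reverse had different types over $E$, these sequences would give the order property, contradicting stability [Sh99, §4].

(3) Let $N=\bigcup_{i<\delta}N_i$ with $\delta$ regular, and let $r$ be the type of the tuple over $N$. We claim that $r$ does not $\theta$-split over some $N'$ of size $\theta$ contained in some $N_i$. For $\delta>\theta$ this is immediate from Fact 2.1(2).

Suppose the claim fails for some $\delta\le\theta$. Build continuous chains $N'_i\le N''_i\le N$ of models of size $\theta$, with $N'_i\le N_i$, such that:

- $N''_{i+1}$ contains witnesses that $r$ splits over $N'_i$;
- $N'_{i+1}$ is universal over $N'_i$ and contains $N''_i\cap N_{i+1}$.

The two chains have the same union, contradicting Fact 2.1(2). This proves the claim. Every submodel of $N$ of size $\theta$ containing $N'$ embeds in $N_i$ over $N'$, so nonsplitting gives (3).

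(4) It suffices to treat one element and $|E|\le\theta$. We may assume that $E\subseteq M_0$ and that the element is $a_*$. Realize $\mathrm{tp}(c/Ea_*)$ by some $c'\in M_1$. Then $c'\in P\cap M_1\subseteq M_0$, so $a_*$ realizes $q|Ec'$. ∎

## 4. The class of blueprints

An *index* is a family $\mathbf Y=(Y_v)$ of linear orders, one for each *variable* $v\in\omega\cup\{*\}$. Morphisms of indices are families of order embeddings. An index is *finite* if it has finitely many points in total. For a linear order $Z$, let $\bar Z$ be the index all of whose components are $Z$.

A *blueprint* is a functor $A$ from finite indices to $K$ and $K$-embeddings. We extend it to all indices by directed colimits. We regard $A$ as a many-sorted structure, with one sort for each isomorphism type of finite index. Put $A\le B$ if $A$ is a subfunctor of $B$ and $A(\mathbf Y)\le B(\mathbf Y)$ for all finite $\mathbf Y$, hence for all $\mathbf Y$.

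The blueprints form an AEC $\mathbf B$ with Löwenheim–Skolem number $\theta$, since the axioms can be checked sort by sort. Elements of $A(\bar\emptyset)$ are called *constants*. A constant has a canonical image in every $A(\mathbf Y)$.

Put $\Lambda=h(\theta)$. This is a strong limit cardinal of cofinality $(2^\theta)^+$, and $h(\kappa)^+<\lambda$ for all $\kappa<\Lambda$. **Apart from a monster model, all blueprints below have size $<\Lambda$.**

A blueprint $A$ is *full* if $|A(\mathbf Y)|\ge\lambda$ whenever every $Y_v$ has size $\ge\lambda$. Such values are $\lambda$-saturated. The blueprint $\mathbf Y\mapsto F(Y_0)$ is full and has size $\theta$. Extensions of full blueprints are full.

A *reindexing* is a functor $L$ from indices to indices that preserves directed unions, together with a natural embedding $\mathbf Y\to L(\mathbf Y)$. Its size is $\theta$ plus the number of points in its values at finite indices. Put $A^L=A\circ L$. This is functorial in $A$, and there is a natural *diagonal* embedding $A\to A^L$, which we treat as an inclusion. We have $(A^L)^{L'}=A^{LL'}$.

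Every element of $A^L$ lies in $C^{L_0}$ for some $C\le A$ and some sub-reindexing $L_0\subseteq L$, both of size $\theta$.

For a finite linear order $Z$, let $L^{\otimes Z}$ be the composite of copies of $L$ indexed by $Z$. Inserting factors by means of $\mathrm{Id}\to L$ makes this functorial in $Z$. Define $L^{\otimes Z}$ for infinite $Z$ by directed colimits.

**Lemma 4.1.** *Let $A\le B$ and $A\le B'$, all of size $\le\kappa$.*

1. *$B$ and $B'$ can be amalgamated over $A$. If finite tuples of constants $\bar c\in B$ and $\bar c'\in B'$ have the same $K$-type over $A(\overline{h(\kappa)})$, the amalgam can be chosen to identify them.*
2. *If $A$ is full, then $B$ embeds over $A$ in $A^L$ for some $L$ of size $\le\kappa$.*

*Proof.* We use Morley's method in the following standard form. Let $Y=h(\kappa)$, and give each finite $s\subseteq Y$ a description from a set of size $2^\kappa$. By Erdős–Rado, there are descriptions $d_j$ ($j<\omega$) such that, for each $k$, some $k$-element set has all its $j$-element subsets described by $d_j$, for all $j\le k$.

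(1) Let $D\in K$ amalgamate $B(\bar Y)$ and $B'(\bar Y)$ over $A(\bar Y)$, identifying $\bar c$ with $\bar c'$. Choose enumerated models $D_s\le D$ of size $\le\kappa$, increasing with $s$ and containing the images of $B(\bar s)$ and $B'(\bar s)$. Describe $s$ by the isomorphism type of the enumerated system $(D_t)_{t\subseteq s}$, together with the maps from $B(\bar t)$ and $B'(\bar t)$.

The $d_j$ define a functor $D^*$ on linear orders, with natural embeddings of $B(\bar Z)$ and $B'(\bar Z)$ into $D^*(Z)$. These agree on $A(\bar Z)$ and identify the tuples. The blueprint $\mathbf Y\mapsto D^*(\sum_vY_v)$ is the required amalgam.

(2) Let $Y'\supseteq Y$ have size $\lambda$. By saturation, $B(\bar Y)$ embeds in $A(\bar Y')$ over $A(\bar Y)$. Choose enumerated sets $J_s\subseteq Y'$ of size $\le\kappa$, increasing with $s$, such that $s\subseteq J_s$ and $B(\bar s)$ maps into $A(\bar J_s)$. Describe $s$ by these orders and maps for all $t\subseteq s$.

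We obtain a functor $J$ on linear orders, with $Z\subseteq J(Z)$, and natural embeddings $B(\bar Z)\to A(\overline{J(Z)})$ over $A(\bar Z)$. Take $L(\mathbf Y)=\overline{J(\sum_vY_v)}$. ∎

Every blueprint contains the constant functor $N_0$, so $\mathbf B$ also has joint embedding. We work in its monster model. Types and saturation of blueprints refer to $\mathbf B$.

A finite tuple of constants is *Morley over the blueprint $A$* if it is Morley over $A(\mathbf Y)$ for every $\mathbf Y$.

**Lemma 4.2.**

1. *Morley tuples of every finite length exist over every blueprint.*
2. *If $\bar a\in B$ is Morley over $A\le B$, then in $B^L$ it is Morley over $A^L$.*
3. *A tuple that is Morley over each member of a chain of full blueprints is Morley over their union.*
4. *Two Morley tuples of the same length over a full $A$ have the same type over $A$. They also have the same type over $A\cup\{c\}$, for any constant $c\in P$.*

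*Proof.* (1) By Lemma 4.1, every blueprint embeds in a reindexing of $\mathbf Y\mapsto F(I_0+Y_0)$. Lemma 3.1(1) supplies one Morley constant. Now iterate.

Part (2) is immediate from the definition. Part (3) follows from Lemma 3.1(3), applied at indices whose components have size $\ge\lambda$.

(4) Let $\kappa$ bound the sizes of the blueprints involved. The model $A(\overline{h(\kappa)})$ lies in a saturated submodel of $A(\bar\lambda)$ of size $<\lambda$. Apply Lemma 3.1(4), weak tameness for finite tuples, and Lemma 4.1(1). ∎

**Lemma 4.3.** *The pair $(E^L,E^{L'})$ has the same type in $E^{LL'}$ as in $E^{L'L}$.*

*Proof.* Let $\kappa$ bound all the sizes, and put $\nu=2^\kappa$. Over a blueprint $A$ of size $\nu$ there are at most $\nu$ types of $\kappa$-tuples. To see this, assume that $A$ is full. By Lemma 4.1(2), each such type is realized in some $A^{L_0}$, and we can shrink $L_0$ to size $\kappa$. There are only $2^\kappa\cdot\nu^\kappa=\nu$ choices for $L_0$ and the tuple.

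Take a linear order $Z$ consisting of a set $Z_0$ of size $\nu$ and $\nu^+$ further points, any two of which are separated by a point of $Z_0$. In $E^{(LL')^{\otimes Z}}$, let $x_z$ and $y_z$ be the copies of $E^L$ and $E^{L'}$ given by the factor $z$. The pair $(x_z,y_w)$ has the first of our two types if $z<w$, and the second if $z>w$. If the two types differed, the $x_z$ would realize $\nu^+$ types over $E^{(LL')^{\otimes Z_0}}$. ∎

## 5. Shifts

From now on, $\kappa,\mu,\nu$ denote cardinals in $[2^\theta,\Lambda)$.

For $v\in\omega$ and a well-order $Z$ of size $<\Lambda$, the *shift* $S_v^Z$ is reindexing by the functor
$$Y_v\longmapsto \sum_{z\in Z}(Y_*+\{z\})+Y_v,$$
which leaves the other components unchanged. Shifts in different variables commute, and $S_v^{Z'}S_v^ZA=S_v^{Z+Z'}A$. The blueprint $S_v^ZA$ is functorial in $Z$ and in $A$, and commutes with directed unions in both. The copies of $Y_*$ are padding, needed only in Lemma 7.3.

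**Lemma 5.1.** *If $A$ is $\theta^+$-saturated, so is $S_v^1A$.*

*Proof.* Let $\sigma$ be the reindexing $Y_v\mapsto Y_*+1+Y_v$. We first show that for every $L$ there is an $L'$ of the same size and a natural embedding $\sigma L\to L'\sigma$ over $\sigma$.

Let $\mathbf Y$ be finite and let $x\in L(\mathbf Y)_u\setminus Y_u$. Embed $Y_u$ in $\mathbb Q$. The cut that $x$ then makes in $\mathbb Q$ is invariant under the automorphisms fixing $Y_u$. So it is $-\infty$, $+\infty$, or immediately to the left or right of some $y\in Y_u$. This *position* of $x$ is independent of the embedding in $\mathbb Q$, is preserved by embeddings of indices, and is weakly increasing in $x$.

For an index $\mathbf Z$, put $J=L(\mathbf Z)_*+L(\mathbf Z)_v$, and define
$$L'(\mathbf Z)_v=J+\sum_{z\in Z_v}(J+\{z\}+J)+J,\qquad L'(\mathbf Z)_u=L(\mathbf Z)_u\quad(u\ne v).$$
In the components $u\neq v$, use the map $L(\mathbf Y)\to L(\sigma\mathbf Y)$. In the component $v$ we must embed $L(\mathbf Y)_*+1+L(\mathbf Y)_v$ over $Y_*+1+Y_v$. Send each new point to its image in the copy of $J$ at its position. Here $+\infty$ of $Y_*$ and $-\infty$ of $Y_v$ are read as the two sides of the point $1$. This gives the embedding.

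Any subobject of $A^\sigma$ of size $\theta$ lies in $C^\sigma$ for some full $C\le A$ of size $\theta$. Any extension of $C^\sigma$ of size $\theta$ embeds over it in some $C^{\sigma L}$, hence in $(C^{L'})^\sigma$. Finally, $C^{L'}$ embeds in $A$ over $C$. ∎

Call a blueprint *rich* if it is a directed union of $\theta^+$-saturated subobjects. Rich blueprints are full. By Lemma 5.1, shifts of rich blueprints are rich. Fix a $\theta^+$-saturated blueprint $A_0$ of size $2^\theta$.

**Lemma 5.2.** *Let $A$ be rich and let $Z\subsetneq Z'$, with $Z'\setminus Z$ cofinal in $Z'$. Then $S_v^{Z'}A$ realizes every 1-type over $S_v^ZA$.*

*Proof.* Write $S=S_v$ and $D=S^ZA$, and let $r$ be a type over $D$. By Lemma 4.1(2), $r$ is realized by some $c\in C^L\le D^L$, where $C\le D$ is full and $C,L$ have size $\theta$. We may take $C\le S^zA_1$, with $z\subseteq Z$ finite and $A_1\le A$ $\theta^+$-saturated.

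Define a reindexing $\tilde L$ by $\tilde L(\mathbf Y)=L^{\otimes Y_v}(\mathbf Y)$. By Lemma 5.1 we can embed $C^{\tilde L}$ in $S^zA_1$ over $C$.

Choose $\xi\in Z'\setminus Z$ above $z$. Let $Z''$ be $Z\cup\{\xi\}$ with $\xi$ replaced by a copy of $\rho=|D|^+$. We have embeddings over $C$:
$$G:=C^{L^{\otimes\rho}}\le S^\rho(C^{\tilde L})\le S^{z+\rho}A\le S^{Z''}A.$$
Let $c_\beta\in G$ be the copy of $c$ in the factor $\beta<\rho$. Under the isomorphisms $S^{Z\cup\{\beta\}}A\cong S^{Z\cup\{\xi\}}A$ over $D$, all the $c_\beta$ correspond to a single element. So it suffices to show that some $c_\beta$ realizes $r$.

Embed $S^{Z''}A$ in some $G^{L'}$ over $G$. Since $\rho>|D|$ is regular, $D$ lands in $E^{L'}$, where $E=C^{L^{\otimes\beta}}$ for some $\beta<\rho$. Also $c_\beta\in E^L$. By Lemma 4.3, we may compute the type of $c_\beta$ over $D$ in $(E^{L'})^L$ instead of $E^{LL'}$. There, $c_\beta$ is the element $c$ of the subobject $D^L$. So its type is $r$. ∎

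Say that $N$ is a *$(\kappa,\tau)$-limit over a set $X$* if it is the union of a continuous chain $(C_i)_{i<\tau}$ of blueprints of size $\kappa$, with $X\subseteq C_0$ and each $C_{i+1}$ universal over $C_i$. The usual back-and-forth argument gives:

> **(L)** If $N$ and $N'$ are $(\kappa,\omega)$-limits over $X$ and $X'$, then any type-preserving bijection $X\to X'$ extends to an isomorphism $N\to N'$.

Call an ordinal *$\kappa$-long* if it equals $\kappa\cdot\gamma$ with $0<\gamma<\kappa^+$.

**Lemma 5.3.** *Let $A$ be rich of size $\le\kappa$, and let $\delta$ be $\kappa$-long. Then $S_v^\delta A$ is a $(\kappa,\tau)$-limit over $A$ for every infinite regular $\tau\le\kappa$.*

*Proof.* Partition $\delta$ into $\kappa$ cofinal sets and list them in order type $\kappa\cdot\tau$. Shifting $A$ by the successive partial unions gives a continuous chain. By Lemma 5.2, each successor term realizes all types over its predecessor. The chain is strictly increasing, so its terms have size $\kappa$ from step $\kappa$ on. Any $\kappa$ further steps give a universal extension [Sh09, II.1.16]. ∎

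Call a $(\kappa,\omega)$-limit *free of size $\kappa$*. It is isomorphic to $S_0^\kappa A_0$. Hence it is rich and $\kappa$-saturated, and every blueprint of size $\le\kappa$ embeds in it.

## 6. Uniqueness for standard cubes

Let $V$ be a finite set. A *complex* on $V$ is a nonempty family $\Delta\subseteq\mathcal P(V)$ closed under subsets. A *system* on $\Delta$ is a functor $\mathbf M:(\Delta,\subseteq)\to\mathbf B$. Its *faces* are its restrictions to $\mathcal P(s)$ for $s\in\Delta$.

A *cube* is a system on $\mathcal P(V)$. Its *top* is $\mathbf M^\top=\mathbf M(V)$, and its *boundary* $\partial\mathbf M$ is its restriction to the proper subsets of $V$.

A *realization* of a system in a blueprint $Q$ is a compatible family of embeddings $\mathbf M(s)\to Q$. Two realizations are *conjugate* if, with their targets placed in the monster, an automorphism carries one to the other. Thus a cube is a boundary together with a realization of it.

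A *pattern* $\pi$ on $V$ is a finite set of variables $v\in\omega$, each equipped with a set $t_v\subseteq V$ and an ordinal $\alpha_v<\Lambda$. It acts on systems by
$$(\pi\mathbf M)(s)=\Big(\prod_{t_v\subseteq s}S_v^{\alpha_v}\Big)\mathbf M(s).$$
This action is functorial, and there is a natural inclusion $\mathbf M\to\pi\mathbf M$. Patterns with disjoint sets of variables commute. Let $\pi^\beta$ be $\pi$ with each $\alpha_v$ replaced by $\alpha_v\cdot\beta$. Then $\pi^\gamma\pi^\beta=\pi^{\beta+\gamma}$, and $(\pi^\beta\mathbf M)_\beta$ is a continuous chain.

A pattern is *$\kappa$-long* if all $\alpha_v<\kappa^+$ and, for every $t\subseteq V$, there is a $v$ with $t_v=t$ and $\alpha_v$ $\kappa$-long. A cube is *standard of size $\kappa$* if it is isomorphic to $\pi A$, where $\pi$ is $\kappa$-long and $A$ is a rich blueprint of size $\le\kappa$, viewed as a constant cube. Faces of standard cubes are standard.

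Applying Lemma 5.3 to a variable with $t_v=V$ gives:

> **(T)** If $\pi$ is $\kappa$-long and $\mathbf M^\top$ is rich of size $\le\kappa$, then $(\pi\mathbf M)^\top$ is a $(\kappa,\omega)$-limit over the image of $\partial\pi\mathbf M$.

**Theorem 6.1.** *Every isomorphism between the boundaries of two standard cubes of the same size extends to an isomorphism of the cubes.*

*Proof.* We use induction on $|V|$, for all sizes at once. For $V=\emptyset$, use (T) and (L).

Assume the theorem in dimensions $\le n$. Extending face by face, any two standard $n$-cubes of the same size are isomorphic. In particular, a standard $n$-cube can be presented using variables outside any given finite set. This has two consequences for a standard $n$-cube $\mathbf a$ of size $\kappa$.

- $T\mathbf a$ is standard of size $\kappa$ if the ordinals of the pattern $T$ are $<\kappa^+$. It is standard of size $\nu$ if $T$ is $\nu$-long and $\nu\ge\kappa$.
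- If $T$ is $\kappa$-long, then $\mathbf a\to T\mathbf a$ is a standard $(n+1)$-cube.

Conversely, every standard $(n+1)$-cube has the form $\mathbf a\to T\mathbf a$: let $T$ consist of the variables whose $t_v$ contains the last coordinate, with that coordinate deleted.

Let $\mathbf a$ be a standard $n$-cube of size $\kappa$, and let $T,T'$ be $\kappa$-long.

**Claim 1.** *Let $b$ be an automorphism of $\partial T\mathbf a$ fixing $\partial\mathbf a$ pointwise. Then some automorphism of the monster extends both $b$ and the identity of $\mathbf a^\top$.*

Suppose not. Let $\nu=2^\kappa$, and let $R$ be a $\nu$-long pattern with variables disjoint from those of $T$. For $\alpha<\nu^+$, the cube $\mathbf c_\alpha=T^\alpha R\mathbf a$ is standard of size $\nu$. The automorphism $Rb$ of $\partial T\mathbf c_0$ fixes $\partial\mathbf c_0$ and extends $b$.

Choose isomorphisms $j_\alpha:\mathbf c_0\to\mathbf c_\alpha$, and put
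$$b_\alpha=(Tj_\alpha)(Rb)(Tj_\alpha)^{-1}.$$
This is an automorphism of $\partial\mathbf c_{\alpha+1}$ fixing $\partial\mathbf c_\alpha$. No automorphism of the monster extends $b_\alpha$ and fixes $j_\alpha(\mathbf a^\top)$ pointwise.

If $\mathrm{cf}(\alpha)=\kappa^+$, then $j_\alpha(\mathbf a^\top)\subseteq\mathbf c_\beta^\top$ for some $\beta<\alpha$. By Fodor's lemma and $\nu^\kappa=\nu$, there is a set $W\subseteq\nu^+$ of size $\nu$ on which $j_\alpha{\restriction}\mathbf a^\top$ is a fixed map $j$. Choose $\gamma<\nu^+$ above $W$.

For each $\eta\subseteq W$, define an increasing continuous sequence of automorphisms $g_{\eta,\alpha}$ of $\partial\mathbf c_\alpha$, by $g_{\eta,0}=\mathrm{id}$ and
$$g_{\eta,\alpha+1}=\begin{cases}b_\alpha\circ Tg_{\eta,\alpha}&\text{if }\alpha\in\eta,\\ Tg_{\eta,\alpha}&\text{otherwise.}\end{cases}$$
By the induction hypothesis, $g_{\eta,\gamma}$ extends to an automorphism $G_\eta$ of $\mathbf c_\gamma$.

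There are $2^\nu$ sets $\eta$, but only $\nu$ maps $\mathbf a^\top\to\mathbf c_\gamma^\top$. So $G_\eta^{-1}j=G_\zeta^{-1}j$ for some $\eta\ne\zeta$. Let $\alpha$ be their first difference, say $\alpha\in\eta$. Then $G_\eta G_\zeta^{-1}$ extends $b_\alpha$ and fixes $j(\mathbf a^\top)$ pointwise. This contradiction proves Claim 1.

**Claim 2.** *For some infinite $\delta<\kappa^+$ there is an isomorphism $k:T^\delta\mathbf a\to T'^\delta\mathbf a$ over $\mathbf a$.*

The cubes $T^{\kappa^+}\mathbf a$ and $T'^{\kappa^+}\mathbf a$ are standard of size $\kappa^+$, so there is an isomorphism $\ell$ between them. It maps $T^\alpha\mathbf a$ onto $T'^\alpha\mathbf a$ for all $\alpha$ in a club. Choose $\alpha$ and $\alpha+\delta$ in this club, with $\delta$ infinite, and choose an isomorphism $j:\mathbf a\to T^\alpha\mathbf a$. Then
$$k=\big(T'^\delta(\ell j)\big)^{-1}\circ\ell\circ T^\delta j$$
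proves Claim 2.

Now consider an isomorphism between the boundaries of $\mathbf a\to T\mathbf a$ and $\mathbf a'\to T'\mathbf a'$. It includes an isomorphism $\mathbf a\to\mathbf a'$. By functoriality of $T'$ we may assume that this is the identity. What remains is an isomorphism $g:\partial T\mathbf a\to\partial T'\mathbf a$ over $\partial\mathbf a$.

Take $\delta$ and $k$ from Claim 2. Since $1+\delta=\delta$, the $(n+1)$-cubes $T\mathbf a\to T^\delta\mathbf a$ and $T'\mathbf a\to T'^\delta\mathbf a$ are standard. Applying the induction hypothesis to their proper faces, extend $g$ to $g':\partial T^\delta\mathbf a\to\partial T'^\delta\mathbf a$.

Apply Claim 1 to $k^{-1}g'$ and the pattern $T^\delta$. It follows that $g$ and the identity of $\mathbf a^\top$ together preserve types. By (T) and (L), they extend to an isomorphism of the tops. ∎

## 7. Independent cubes

A cube is *independent of size $\kappa$* if its entries are rich of size $\kappa$, and $\pi\mathbf M$ is standard for all $\kappa$-long $\pi$ that avoid some fixed finite set of variables.

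**Lemma 7.1.** *Let $\mathbf M$ be a system on the proper subsets of $V$ whose faces are independent of size $\kappa$. There are a realization $f_0$ of $\mathbf M$ and a finite set $W$ of variables with the following property. If a cube $\mathbf N$ is obtained from a realization conjugate to $f_0$, with rich top of size $\kappa$, then $\pi\mathbf N$ is standard for every $\kappa$-long $\pi$ avoiding $W$.*

*Consequently, every system whose faces are independent of size $\kappa$ extends to an independent cube.*

*Proof.* Fix a $\kappa$-long $\pi_0$ such that the faces of $\pi_0\mathbf M$ are standard. By Theorem 6.1, applied face by face, $\pi_0\mathbf M$ is the boundary of a standard cube $\mathbf E_0$. Let $f_0$ be the resulting realization of $\mathbf M$ in $\mathbf E_0^\top$. Let $W$ contain the variables of $\pi_0$ and the exceptional variables of all the faces.

Let $\pi$ be $\kappa$-long and avoid $W$. As before, $\pi\mathbf M=\partial\mathbf E$ for a standard $\mathbf E$. The cubes $\pi\mathbf E_0$ and $\pi_0\mathbf E$ are standard and have the same boundary $\pi\pi_0\mathbf M$. By Theorem 6.1 they are isomorphic over it. Hence the realizations of $\pi\mathbf M$ in $(\pi\mathbf E_0)^\top$ and in $\mathbf E^\top$ are conjugate.

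Since shifts are functors, the first of these is conjugate to the realization in $(\pi\mathbf N)^\top$. By (T) and (L), $\pi\mathbf N\cong\mathbf E$. For the last assertion, add the missing faces in order of size. ∎

**Lemma 7.2.** *Let $\mathbf N$ be an independent cube on $V$. For each $i\in V$, let $a_i\in\mathbf N(\{i\})$ be a constant that is Morley over $\mathbf N(\emptyset)$. Then $(a_i)_{i\in V}$ is Morley over $\mathbf N(\emptyset)$.*

*Proof.* Let $\mathbf E=\pi\mathbf N$ be standard. By Lemma 4.2(2), each $a_i$ is Morley over $\mathbf E(\emptyset)$. A presentation of $\mathbf E$ as a standard cube shows that, for some product of shifts $\sigma$,
$$\mathbf E(V\setminus\{i\})=\mathbf E(\emptyset)^\sigma\le\mathbf E(\{i\})^\sigma\le\mathbf E^\top.$$
By Lemma 4.2(2) again, $a_i$ is Morley over $\mathbf E(V\setminus\{i\})$, which contains the other $a_j$. ∎

A *$\kappa$-hull* is an elementary submodel $\mathfrak H$ of a sufficiently large $H(\Theta)$, of size $\kappa$, with $\kappa+1\subseteq\mathfrak H$. We always assume that it contains a code for $K$ and the objects under discussion. Then $\mathfrak H\cap A\le A$, and
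$$\mathfrak H\cap S_v^\alpha A=S_v^{\mathfrak H\cap\alpha}(\mathfrak H\cap A).$$
If $A$ is free of size $\mu>\kappa$, then $\mathfrak H\cap A$ is free of size $\kappa$. This is because $A\cong S_0^\mu A_0$ and the order type of $\mathfrak H\cap\mu$ is $\kappa$-long.

If $\mathbf N$ is independent of size $\mu$, Theorem 6.1 gives $\mu$-long patterns $\pi,R$ and an isomorphism $\varphi:\pi\mathbf N\to RA_0$.

**Lemma 7.3.** *In this situation, let $\mathfrak H$ be a $\kappa$-hull with $\kappa<\mu$, and put $\mathbf n=\mathfrak H\cap\mathbf N$. There are a reindexing $L$ and an embedding of cubes $e:\mathbf N\to\mathbf n^L$ that extends the diagonal embedding of $\mathbf n$.*

*Moreover, $L$ and $e{\restriction}\partial\mathbf N$ depend only on $\pi$, $R$, the restriction of $\varphi$ to the boundary, and the intersections of $\mathfrak H$ with $\partial\mathbf N$ and with the ordinals occurring in $\pi$ and $R$.*

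*Proof.* Let $\pi_{\mathfrak H}$ and $R_{\mathfrak H}$ be obtained by replacing each $\alpha_v$ by $\mathfrak H\cap\alpha_v$. Then $\varphi$ restricts to an isomorphism $\pi_{\mathfrak H}\mathbf n\to R_{\mathfrak H}A_0$.

Let $\gamma$ be the largest ordinal occurring in $R$. For every variable $u$, including $*$, put
$$L_0(\mathbf Y)_u=\sum_{\xi<\gamma}(Y_*+\{\xi\})+Y_u.$$
For each variable $v$ of $R$ there is a natural order embedding
$$\sum_{\xi<\alpha_v}(Y_*+\{\xi\})+Y_v\ \longrightarrow\sum_{\xi\in\mathfrak H\cap\alpha_v}\big(L_0(\mathbf Y)_*+\{\xi\}\big)+L_0(\mathbf Y)_v,$$
defined as follows.

- On $Y_v$ and on the blocks with $\xi\in\mathfrak H$, it is induced by $\mathbf Y\to L_0(\mathbf Y)$.
- A block with $\xi\notin\mathfrak H$ goes to the $\xi$-th block of the copy of $L_0(\mathbf Y)_*$ that precedes the next element of $\mathfrak H\cap\alpha_v$.
- If there is no next element, it goes to the $\xi$-th block of $L_0(\mathbf Y)_v$.

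Using $\mathbf Y\to L_0(\mathbf Y)$ in the unshifted components, we get an embedding of cubes $RA_0\to(R_{\mathfrak H}A_0)^{L_0}$. It extends the diagonal embedding of $R_{\mathfrak H}A_0$.

Let $\sigma$ be the product of all the shifts in $\pi_{\mathfrak H}$. Take $L=\sigma L_0$, and let $e$ be the composite
$$\mathbf N\to\pi\mathbf N\xrightarrow{\ \varphi\ }RA_0\to(R_{\mathfrak H}A_0)^{L_0}\xrightarrow{(\varphi^{-1})^{L_0}}(\pi_{\mathfrak H}\mathbf n)^{L_0}\to\mathbf n^{\sigma L_0}.$$
By naturality, $e$ is the diagonal embedding on $\mathbf n$. The dependence statement is visible from the formula. ∎

## 8. Rigid skeleta

An *$n$-skeleton of size $\kappa$* is a functor $M$ from linear orders with at most $n$ points to free blueprints of size $\kappa$. If $n\ge1$, it also has a distinguished constant $a\in M(1)$, and the images of $a$ in each $M(s)$ must form a Morley tuple over $M(\emptyset)$.

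Let $\Delta$ be a complex on a finite linear order $V$ whose members have at most $n$ points. Then $M$ gives a system $M|\Delta$. An *admissible realization* of $M|\Delta$ consists of a realization $f$ and constants $(a_i)_{i\in V}$, called its *points*, such that:

- $(a_i)_{i\in V}$ is Morley over $f(M(\emptyset))$;
- $a_i=f_{\{i\}}(a)$ whenever $\{i\}\in\Delta$.

Conjugacy of admissible realizations is required to respect the points. We call $M$ *rigid* if, for every such $V$ and $\Delta$, any two admissible realizations of $M|\Delta$ are conjugate. Every $0$-skeleton is rigid, by Lemma 4.2(4).

Write $\partial s$ for the complex of proper subsets of $s$.

**Lemma 8.1.** *Let $M$ be a rigid $n$-skeleton. The cube $M|\mathcal P(s)$ is independent whenever $|s|\le n$. For $|s|\le n+1$, the system $M|\partial s$ has an admissible realization, and every admissible realization is conjugate, as a realization, to the $f_0$ of Lemma 7.1.*

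*Proof.* We use induction on $|s|$. The case $s=\emptyset$ is immediate. For $|s|=1$, all realizations of $M|\partial s$ are conjugate, and Lemma 4.2(1) supplies the point. For $|s|\ge2$, the realization $f_0$ is admissible by Lemma 7.2, so rigidity gives the second assertion. If $|s|\le n$, the realization in $M(s)$ is admissible, so $M|\mathcal P(s)$ is independent by Lemma 7.1. ∎

**Lemma 8.2.** *Let $M$ be a rigid $n$-skeleton of size $\mu$, and let $\mathfrak H$ be a $\kappa$-hull with $\kappa<\mu$. Then $m=\mathfrak H\cap M$ is a rigid $n$-skeleton of size $\kappa$.*

*Proof.* The entries of $m$ are free. Given $\Delta$, Lemmas 8.1 and 7.1 extend $M|\Delta$ to an independent cube, which we may take in $\mathfrak H$. Lemma 7.3 then gives an embedding $e:M|\Delta\to(m|\Delta)^L$ over $m|\Delta$.

If $f$ is an admissible realization of $m|\Delta$ in $Q$, then $f^L\circ e$ is a realization of $M|\Delta$ in $Q^L$ that extends $f$. It is admissible by Lemma 4.2(2). So any two admissible realizations of $m|\Delta$ extend to admissible realizations of $M|\Delta$, and these are conjugate. ∎

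**Proposition 8.3.** *Let $M$ be a rigid $n$-skeleton of size $\kappa^+$, and let $X\subseteq M$ have size $\le\theta$. There is a rigid $(n+1)$-skeleton $M'$ of size $\kappa$ whose restriction to orders with at most $n$ points is a subskeleton of $M$ containing $X$.*

*Proof.* Write $\partial$ for the complex of proper subsets of $\{0,\dots,n\}$.

**Step 1: canonical extensions.** Apply Lemma 7.1 to $M|\partial$, and fix a $\kappa^+$-long $\pi$ avoiding the resulting set $W$. Fix a $\kappa^+$-long $R$ and an isomorphism $\varphi_0:\pi(M|\partial)\to\partial RA_0$.

Take a continuous chain $(\mathfrak H_\beta)_{\beta<\kappa^+}$ of $\kappa$-hulls that contain these data and $X$, and whose union includes $\kappa^+$. By Lemma 8.2, each $m_\beta=\mathfrak H_\beta\cap M$ is rigid. The formula in Lemma 7.3, applied on the boundary, gives embeddings
$$e_\beta:M|\partial\to(m_\beta|\partial)^{L_\beta}$$
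over $m_\beta|\partial$.

Let $f$ be an admissible realization of $m_\beta|\partial$ in a blueprint $N$ of size $\kappa$, and let $\beta<\gamma<\kappa^+$. An *extension of $(N,f)$ to level $\gamma$* is an admissible realization of $m_\gamma|\partial$, in some $Q\ge N$, that extends $f$ and has the same points.

One such extension is the restriction of $f^{L_\beta}\circ e_\beta$, with $Q=N^{L_\beta}$. Call an extension *canonical* if it is conjugate to this one over $N$.

**Step 2: a top all of whose extensions are canonical.** Build increasing continuous sequences, indexed by $\alpha<\kappa^+$, of ordinals $\beta(\alpha)<\kappa^+$, blueprints $N_\alpha$ of size $\kappa$, and admissible realizations $f_\alpha$ of $m_{\beta(\alpha)}|\partial$ in $N_\alpha$.

Start with any admissible realization. At a successor step, choose a noncanonical extension of $(N_\alpha,f_\alpha)$ if there is one at any level. Otherwise choose a canonical extension to the next level. In both cases take $N_{\alpha+1}$ universal over $N_\alpha$. At limits take unions, which are admissible by Lemma 4.2(3).

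The union $N=\bigcup_\alpha N_\alpha$ is saturated of size $\kappa^+$, hence rich. The union $f=\bigcup_\alpha f_\alpha$ is an admissible realization of $M|\partial$ in $N$. Let $\mathbf N$ be the resulting cube. By Lemmas 8.1 and 7.1, $\pi\mathbf N$ is standard. By Theorem 6.1, $\varphi_0$ extends to an isomorphism $\varphi:\pi\mathbf N\to RA_0$.

Take a $\kappa$-hull $\mathfrak H$, in a larger $H(\Theta)$, that contains the whole construction and for which $\alpha=\mathfrak H\cap\kappa^+$ has cofinality $\omega$. Then
$$\beta(\alpha)=\alpha,\qquad \mathfrak H\cap N=N_\alpha,\qquad \mathfrak H\cap\bigcup_\beta\mathfrak H_\beta=\mathfrak H_\alpha.$$
Apply Lemma 7.3 to $\mathbf N$ and $\mathfrak H$. By its dependence statement, the boundary part of the resulting embedding is exactly $e_\alpha$. So its top part is an embedding $N\to N_\alpha^{L_\alpha}$ over $N_\alpha$ that carries $f$ to $f_\alpha^{L_\alpha}\circ e_\alpha$.

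Thus the extension $f_{\alpha+1}$ is canonical. We would have chosen a noncanonical one had any existed. Therefore:

> **(∗)** For each $\gamma\in(\alpha,\kappa^+)$, all extensions of $(N_\alpha,f_\alpha)$ to level $\gamma$ are conjugate over $N_\alpha$.

Since $\mathrm{cf}(\alpha)=\omega$, the blueprint $N_\alpha$ is free. Define $M'$ by adding $M'(n+1)=N_\alpha$ to $m_\alpha$, with structure maps given by $f_\alpha$. If $n=0$, the distinguished constant is the point of $f_\alpha$.

**Step 3: $M'$ is rigid.** Let $\Delta'$ be a complex on $V$ whose members have at most $n+1$ points. We use induction on the number of members with exactly $n+1$ points. If there are none, use the rigidity of $m_\alpha$.

Otherwise let $s$ be such a member, and put $\Delta=\Delta'\setminus\{s\}$. Fix an admissible realization $u$ of the large system $M|\partial s$ in the monster, with points $(a_i)_{i\in s}$. We construct an admissible realization $g$ of $M'|\Delta$ such that

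- $g$ agrees with $u$ on $m_\alpha|\partial s$;
- $g(M'(t))\subseteq u(M(t\cap s))$ for every $t\in\Delta$.

The second condition makes sense because $t\cap s\neq s$ for $t\in\Delta$.

First choose points $(a_i)_{i\in V\setminus s}$ in the $\kappa^+$-saturated blueprint $u(M(\emptyset))$, forming a Morley tuple over $u(m_\alpha(\emptyset))$. The tuple $(a_i)_{i\in s}$ is Morley over all of $u(M(\emptyset))$. So $(a_i)_{i\in V}$ is Morley over $u(m_\alpha(\emptyset))$, by Lemma 3.1(2).

Next define $g_t$ for $t\not\subseteq s$ by induction on $|t|$. The maps already defined on $\partial t$, together with the points $(a_i)_{i\in t}$, form an admissible realization of $m_\alpha|\partial t$ inside $u(M(t\cap s))$. By rigidity of $m_\alpha$, it is conjugate to the realization in $M'(t)$. So it extends to an embedding of $M'(t)$ in the monster that respects the points. By $\kappa^+$-saturation, we can take this embedding into $u(M(t\cap s))$. This completes the construction of $g$.

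Since $g$ has size $\kappa$, there is $\gamma\in(\alpha,\kappa^+)$ such that the image of $m_\gamma|\partial s$ under $u$ contains the range of $g$ and the points $a_i$ for $i\notin s$.

Now take two admissible realizations of $M'|\Delta'$. By the induction hypothesis, we may assume that both extend $g$ and have its points. They then differ only in their embeddings $k_1,k_2$ of $M'(s)=N_\alpha$.

Identifying $N_\alpha$ with its image under either $k_j$ makes $u{\restriction}(m_\gamma|\partial s)$ an extension of $(N_\alpha,f_\alpha)$ to level $\gamma$. By (∗), some automorphism carries $k_1$ to $k_2$ while fixing $u(m_\gamma|\partial s)$ and $(a_i)_{i\in s}$ pointwise. This automorphism fixes the range of $g$ and all the points. So the two realizations are conjugate. ∎

Rigidity forces elements of $P$ to be independent of their indices.

**Lemma 8.4.** *Let $M$ be a rigid $n$-skeleton, let $2k\le n$, and let $c\in M(k)$ be a constant in $P$. Let $s$ and $s'$ be the first and second halves of $2k$. Then the images of $c$ in $M(2k)$ along $s$ and along $s'$ are equal.*

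*Proof.* Place $M(k)$ in the monster, and let $\bar a$ be its points. Choose a $k$-tuple $\bar a'$ that is Morley over $M(k)$. By Lemma 4.2(4), some automorphism $g$ fixes $M(\emptyset)\cup\{c\}$ pointwise and sends $\bar a$ to $\bar a'$.

Use the identity on $s$ and $g$ on $s'$. This gives an admissible realization of $M|(\mathcal P(s)\cup\mathcal P(s'))$ in which the two copies of $c$ coincide. By rigidity, it is conjugate to the realization in $M(2k)$. ∎

## 9. Proof of Theorem 2.2

Taking constants in each entry turns an $n$-skeleton into a functor to $K$, which we call its *constant part*.

Consider functors $\mathbf t$ from linear orders with at most $n$ points to models in $K$ of size $\theta$, with a distinguished element $a\in\mathbf t(1)$ if $n\ge1$. Call $\mathbf t$ *extendible* if, for unboundedly many $\kappa<\Lambda$, it embeds in the constant part of a rigid $n$-skeleton of size $\kappa$, preserving $a$. By Lemma 8.2, this then holds for every $\kappa\in[2^\theta,\Lambda)$. For $n=0$, the named model $N_0$ of Section 3 is extendible.

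*Every extendible $\mathbf t$ of dimension $n$ is contained in an extendible functor of dimension $n+1$.* For each $\kappa$, embed $\mathbf t$ in a rigid $n$-skeleton of size $\kappa^+$. By Proposition 8.3, $\mathbf t$ lies in a rigid $(n+1)$-skeleton of size $\kappa$. Choose a subfunctor $\mathbf t^\kappa$ of its constant part, consisting of strong submodels of size $\theta$ and containing $\mathbf t$ and $a$. There are at most $2^\theta$ isomorphism types of such functors over $\mathbf t$, while $\mathrm{cf}(\Lambda)>2^\theta$. So one type occurs for unboundedly many $\kappa$.

We obtain extendible functors $\mathbf t_0\le\mathbf t_1\le\cdots$ of increasing dimension. Their union $\mathbf t$ is a functor from all finite linear orders to $K$. Extend it to all linear orders by directed colimits, and consider the model $\mathbf t(\lambda)$.

The copies of $a$ indexed by the points of $\lambda$ are distinct, because any two of them form a Morley pair. Hence $|\mathbf t(\lambda)|=\lambda$.

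Every element of $P$ in $\mathbf t(\lambda)$ is the image $c_s$ of some $c\in P\cap\mathbf t(k)$ along a $k$-element set $s\subseteq\lambda$. Choose $n\ge2k$ with $c\in\mathbf t_n(k)$. Lemma 8.4 shows that $c_s=c_{s'}$ whenever $s$ lies entirely below $s'$. Any two $k$-element subsets of $\lambda$ lie below a common third one, so $c_s$ does not depend on $s$.

Therefore $\mathbf t(\lambda)$ has at most $\theta$ elements in $P$. But $\mathbf t(\lambda)$ is saturated by Fact 2.1(1), and $p$ has more than $\theta$ realizations. This contradiction proves Theorem 2.2, and with it Theorems A–D. ∎
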